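# N-waves and source solutions of scalar multi-D conservation laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** In one space dimension, integrable solutions of a scalar conservation law tend to N-waves. We find the large-time profile in every dimension, for every smooth flux whose nonlinear part is not flat at the origin. Generically it is an N-wave whose mass forms a second, transversal N-wave, evolving in the time $\log t$. For the multi-D Burgers equation, compactly supported solutions of non-zero mass decay exactly like $t^{-1/2}(\log t)^{-1/4}$. In the plane, we also prove that a positive measure is the initial trace of a solution if and only if its first marginal does not charge sets of zero logarithmic capacity.

**Notations.** Lebesgue norms in the space variables are written $\|\cdot\|_p$, and $|E|$ is the measure of a set. We put $s^\pm=\max(\pm s,0)$. The constant $C$ may change from line to line. The classical results (A1)–(A6) are stated in the Appendix.

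## 1 Introduction

Let $d\ge2$ and let $f:\mathbb R\to\mathbb R^d$ be smooth. We study the entropy solutions of
$$\partial_tu+\operatorname{div}f(u)=0,\qquad u(0)=a\in L^1(\mathbb R^d).\tag{1}$$
Kružkov's semigroup $S_t$ [6] preserves the order and the mass, and contracts the $L^1$-distance. It extends by continuity from $L^1\cap L^\infty$ to $L^1$, and we write $u(t)=S_ta$. In a suitable moving frame, $f(0)=f'(0)=0$. We make a single assumption:

> **(F)** There is a least integer $k\ge2$ such that $f^{(k)}(0)\neq0$.

Every non-affine analytic flux satisfies it. The main example is the multi-D Burgers equation, where $f(s)=(s^2,\dots,s^{d+1})$.

In one dimension, with $f(s)\sim s^k$, the large-time behaviour has been known since Lax [7] and Liu & Pierre [9]. Introduce the centred rarefaction, its primitive and its truncations:
$$R(t,x)=\Big(\frac{x^+}{kt}\Big)^{\frac1{k-1}},\qquad \sigma(t,x)=\int_0^xR=(k-1)tR^k,\qquad N_m=R\,\mathbf 1_{\{\sigma<m\}}.\tag{2}$$
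A non-negative solution of mass $m$ approaches the N-wave $N_m$ in $L^1(\mathbb R)$. We answer the following question.

> *What replaces the N-wave in several space dimensions?*

Earlier work provides decay. Silvestre [16] proved algebraic decay in $L^\infty$ for non-degenerate fluxes. For the Burgers equation, Serre & Silvestre [15] obtained the scale-invariant bound, which is $t^{-1/2}$ when $d=2$. Serre [13] took up the question of the profile, which led him to initial data that are measures. To our knowledge, no profile was known when $f$ does not take its values on a line. The usual rescaling argument fails, because the Burgers equation has no solution issued from a Dirac mass. As far as we know, this obstruction was first observed in [13].

There are two cases. We call the flux *resonant* if $f^{(k)}(0)$ and $f^{(k+1)}(0)$ are linearly independent. This is the generic situation, and it includes the Burgers equation. In suitable linear coordinates,
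$$\begin{array}{lll}\text{non-resonant:}& f(s)=(s^k+\gamma s^{k+1},0)+O(s^{k+2}),&(x,z)\in\mathbb R\times\mathbb R^{d-1},\\ \text{resonant:}& f(s)=(s^k,s^{k+1},0)+O(s^{k+2}),&(x,y,z)\in\mathbb R\times\mathbb R\times\mathbb R^{d-2}.\end{array}$$
In the first case we set $W_M(t,x)=N_M(t,x)$. In the second we set, for $t>1$,
$$W_M(t,x,y)=N_{m_M(\tau,y)}(t,x),\qquad m_M(\tau,y)=\frac y\tau\,\mathbf 1_{\{0<y<\sqrt{2M\tau}\}},\qquad \tau=\frac{\log t}{k-1}.\tag{3}$$
The letter $\tau$ keeps this meaning throughout. We denote by $\check W_M$ the image of $W_M$ under $x\mapsto(-1)^{k+1}x$, $y\mapsto(-1)^ky$.

**Theorem 1.1.** *Assume* (F) *and let $a\in L^1(\mathbb R^d)$. There exist non-negative integrable functions $M_\pm(z)$ such that*
$$\|u^+(t)-W_{M_+(z)}(t)\|_1+\|u^-(t)-\check W_{M_-(z)}(t)\|_1\longrightarrow0\qquad(t\to+\infty).$$

In the resonant case with $d=2$ there is no variable $z$, and $M_\pm$ are numbers. For instance, every non-negative solution of mass $M$ of the planar Burgers equation approaches
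$$\frac x{2t}\;\mathbf 1\Big\{x>0,\quad \frac{x^2\log t}{4t}<y<\sqrt{2M\log t}\Big\}.$$
Whatever the dimension, the mass spreads in at most two directions. The logarithm also appears in the amplitude.

**Theorem 1.2.** *Consider the multi-D Burgers equation, $d\ge2$, with a bounded, compactly supported datum. Then*
$$\|u(t)\|_\infty\le C\,t^{-1/2}(\log t)^{-1/4}\qquad(t\ge2).$$
*Unless $M_+=M_-=0$, and in particular whenever $\int a\ne0$, a lower bound of the same order holds for large $t$.*

Our method comes from Serre's work [14] on the stability of shocks between two constants. He observed that the two-valued solutions form a very large family, described by a cone condition on the front. He used them as barriers and as Lyapunov functions, identified the limit by LaSalle's principle, and controlled the amplitude by dispersion. We replace the two constants by $0$ and $R$. The fronts are then no longer steady. They are sheared, and the shear is a one-dimensional Burgers equation in the variables $(\tau,y)$.

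The same logarithm governs small times. Consider the planar Burgers equation and a finite measure $\mu\ge0$ on $\mathbb R^2$. A *source solution* is a map $u:(0,\infty)\to L^1\cap L^\infty$ such that $u\ge0$, $u(t+s)=S_su(t)$, and $u(t)\to\mu$ narrowly as $t\to0$.

**Theorem 1.3.** *A source solution of $u_t+(u^2)_x+(u^3)_y=0$ with datum $\mu$ exists if and only if $\mu(E\times\mathbb R)=0$ for every Borel set $E\subset\mathbb R$ of zero logarithmic capacity.*

Thus the length measure of a segment is admissible unless the segment is vertical. The Cantor measure, placed on the $x$-axis, is admissible too.

Theorem 1.1 requires no condition of sign, size or regularity on the datum. On the other hand, it gives no rate of convergence, and in general no formula for $M_\pm$. Theorem 1.3 does not address uniqueness.

**Plan of the paper.** Section 2 describes the non-planar N-waves of a model equation in the plane. Section 3 establishes the large-time behaviour for that model. Theorems 1.1 and 1.2 are deduced in Section 4, and Theorem 1.3 is proved in Section 5.

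## 2 Non-planar N-waves

In this section and the next, we consider non-negative entropy solutions of
$$u_t+(u^k)_x+(u^{k+1})_y=0.\tag{4}$$
For $h,T>0$, the transformation
$$u\longmapsto h^{-1}u(Tt,h^{k-1}Tx,\ell y),\qquad \ell:=h^kT,\tag{5}$$
preserves (4), fixes $R$, and maps $N_m$ to $N_{m/\ell}$. We have $\sigma_x=R$ and $\sigma_t=-R^k$. On $\{t>0,\,x>0\}$ we may use the coordinates $(\tau,\sigma,y)\in\mathbb R\times(0,\infty)\times\mathbb R$.

**Proposition 2.1.** *Let $u=R\theta$, where $\theta$ takes values in $\{0,1\}$. If $u$ is an entropy solution of* (4)*, then*
$$\theta_\tau+\sigma\theta_y=0,\qquad \theta_\sigma+c\,\theta_y\le0\tag{6}$$
*in the sense of distributions, with $c=1$. Conversely, if* (6) *holds for both $c=1$ and $c=2$, then $u$ is an entropy solution.*

*Proof.* The line $x=0$ contributes nothing, because $u\le R$ and $R$ vanishes there continuously. In $x>0$ the function $R$ is a smooth solution, so (4) reduces to
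$$\theta_t+R^{k-1}\theta_x+R^k\theta_y=0.$$
This is the first relation in (6). The inequality for the entropy $(u-s)^+$, $s>0$, is trivial where $R<s$. Where $R>s$ it reads
$$(R-s)\theta_t+(R^k-s^k)\theta_x+(R^{k+1}-s^{k+1})\theta_y\le0.$$
Eliminating $\theta_t$ and using $\theta_x=R\theta_\sigma$, we obtain
$$\theta_\sigma+c(s/R)\,\theta_y\le0,\qquad c(r)=\frac{1-r^k}{1-r^{k-1}}\in[1,2].$$
Letting $s\to0$ proves the first assertion. Under the converse assumptions, $\theta$ is locally $BV$, and every entropy inequality is a combination of the two given ones with non-negative coefficients. ∎

Apply this to $\theta=\mathbf 1_{\{\sigma<m(\tau,y)\}}$. We find that $N_{m(\tau,y)}(t,x)$ is an exact entropy solution of (4) whenever $m\ge0$ is Lipschitz and
$$m_\tau+mm_y=0,\qquad m_y\le\tfrac12.\tag{7}$$
These solutions will serve as barriers. A two-valued solution which exists for all $\tau\in\mathbb R$ is much more rigid.

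**Lemma 2.1.** *Let $u\le N_\Lambda$ be an entropy solution on $\{t>0\}$ such that $u\in\{0,R\}$ almost everywhere. Then $u=N_m$ for a constant $m$.*

*Proof.* By (6), $\theta=\Theta(\sigma,y-\sigma\tau)$, and $\Theta_\sigma+(1-\tau)\Theta_y\le0$ for all real $\tau$. Letting $\tau\to\pm\infty$ gives $\Theta_y=0$, and then $\Theta_\sigma\le0$. ∎

### 2.1 Lyapunov functions

Let $u$ be any solution with $0\le u\le R$. For smooth $\psi$, equation (4) gives
$$\partial_t(\psi(\sigma)u)+\partial_x(\psi(\sigma)u^k)+\partial_y(\psi(\sigma)u^{k+1})=-\psi'(\sigma)D[u],\tag{8}$$
where
$$D[u]:=Ru\,(R^{k-1}-u^{k-1})\ge0.$$
Since $(u-N_\kappa)^+=u\mathbf 1_{\{\sigma>\kappa\}}$, this identity describes the decay of all the Lyapunov functions $\|(u-N_\kappa)^+\|_1$ at once. The dissipation $D$ vanishes exactly where $u\in\{0,R\}$.

The next lemma is a local form of LaSalle's principle. We write
$$q[v]=\int v\,dx,\qquad e(v)=\int_0^1\!\!\int_0^1\!\!\int_{\mathbb R}|v-N_{q[v]}|\,dx\,dy\,d\tau.$$

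**Lemma 2.2.** *For all $\Lambda,\varepsilon>0$ there is an $L>1$ with the following property. If $v$ is an entropy solution on $\{|\tau|<L\}$ such that*
$$0\le v\le N_\Lambda,\qquad \int_{|\tau|<L,\ |y|<L}D[v]\,dt\,dx\,dy\le\frac1L,$$
*then $e(v)\le\varepsilon$.*

*Proof.* Otherwise there are counterexamples $v_L$ with $L\to\infty$. By (A1), a subsequence converges in $L^1_{\rm loc}$ to an entropy solution $v\le N_\Lambda$ on $\{t>0\}$, with $D[v]=0$. By Lemma 2.1, $v=N_m$. The supports are locally uniformly bounded in $x$, so $e(v_L)\to e(v)=0$. This is a contradiction. ∎

## 3 Large-time behaviour for the model equation

We first record two properties of the profiles, valid in both cases of Theorem 1.1. The profiles are ordered, so that
$$\|N_m(t)-N_{m'}(t)\|_1=|m-m'|,\qquad\|W_M(t)-W_{M'}(t)\|_1=|M-M'|.\tag{9}$$
Next, a fixed translation in $t$, $x$ or $y$ changes $W_M(t)$ by $o(1)$ in $L^1$ as $t\to\infty$. Indeed, the measures $\partial_xN_m(t)$ and $\partial_tN_m(t)$ have masses $O((m/t)^{1/k})$ and $O(m/t)$, and bounded translations in $(\tau,y)$ change $m_M(\tau)$ by $o(1)$ in $L^1(\mathbb R)$.

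**Proposition 3.1.** *Every non-negative solution of* (4) *with integrable datum of mass $M$ satisfies $\|u(t)-W_M(t)\|_1\to0$.*

By contraction and (9), it suffices to treat a non-zero datum $a\in C^1_c$. We prescribe it at the time $t_0$ for which $\tau=2$. We translate it in $x$ so that $a\le R(t_0,\cdot)$, and then in $y$ so that $\sigma(t_0,x)<y/2$ on its support.

The function $m=\min(K,y^+/\tau)$ satisfies (7) for $\tau\ge2$. For $K$ large, the comparison principle yields
$$0\le u\le N_{y^+/\tau}\qquad(\tau\ge2).\tag{10}$$
We write $q(\tau,y)=\int u\,dx$.

**Lemma 3.1.** *There are constants $C,\Lambda$ such that, for $\tau\ge2$,*
$$TV_y(yq)\le C,\qquad t\|u(t)\|_\infty^k\le C\tau^{-1/2},\qquad \operatorname{supp}u(t)\subset\{0\le y\le\Lambda\sqrt\tau\}.$$
*In particular $u\le N_{\Lambda/\sqrt\tau}$.*

*Proof.* Following Bénilan & Crandall [2], we apply the contraction property to $u$ and its transform (5), with $T=1$ and $\ell$ close to $1$. Integrating in $x$, we obtain
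$$\int|\ell^{-1}q(\tau,\ell y)-q(\tau,y)|\,dy\le C|\ell-1|.$$
Thus $yq_y-q$ is a measure of bounded mass, and so is $(yq)_y=(yq_y-q)+2q$. This is the first estimate. Together with (10), it implies for $y>0$
$$q\le\min(y/\tau,C/y)\le C\tau^{-1/2}.$$

Let $A(t)=t\|u(t)\|_\infty^k$. Fix $t$ and apply (5) with $T=t$ and $h=\|u(t)\|_\infty$, so that $\ell=A(t)$. The new solution $v$ satisfies $v(1)\le1$ and $q[v(1)]\le C\tau^{-1/2}/A(t)$.

In a strip $|y-y_1|<1$, the function $v(2)$ depends only on $v(1)$ in $|y-y_1|<k+2$. Hence (A2) gives
$$\|v(2)\|_\infty\le C\big(\tau^{-1/2}/A(t)\big)^{\gamma_0}.$$
So $A(2t)\le A(t)/2$ as soon as $A(t)\sqrt\tau$ exceeds a fixed constant. Since $A(2t)\le2A(t)$ in any case,
$$A(2t)\le\tfrac12A(t)+C\tau^{-1/2}.$$
Doubling $t$ adds a constant to $\tau$, and the second estimate follows by iteration.

Finally, the support expands in the $y$-direction with speed at most $(k+1)A(t)/t$. The integral of this speed up to time $t$ is $O(\sqrt\tau)$. ∎

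We now show that, on most horizontal lines, the solution is close to an N-wave.

**Lemma 3.2.** *As the real parameter $n$ tends to infinity,*
$$\frac1n\int_n^{2n}\|u-N_q\|_1\,d\tau\longrightarrow0.$$

*Proof.* Integrate (8) with $\psi(\sigma)=\sigma$. Since $\sigma\le\Lambda\tau^{-1/2}$ on the support of $u$,
$$\int_{\tau>n/2}D[u]\,dt\,dx\,dy\le Cn^{-1/2}.\tag{11}$$

Put $\ell=n^{-1/2}$. Cover the rectangle $n\le\tau\le2n$, $0\le y\le\Lambda\sqrt{2n}$ by a grid of $O(n^2)$ cells of size $1\times\ell$. Each cell $j$ is mapped onto the unit square by a translation in $y$ and a transformation (5) with $h^kT=\ell$. Call $v_j$ the transformed solution. It satisfies $v_j\le N_{2\Lambda}$ for $\tau>-n/2$, and so $e(v_j)\le4\Lambda$.

Under this change of variables, $\int D\,dt\,dx\,dy$ scales like $\ell^3$, and $\int|u-N_q|\,dx\,dy\,d\tau$ scales like $\ell^2$. The quantity to be estimated is therefore at most $n^{-2}\sum_je(v_j)$.

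Fix $\varepsilon$, and take $L$ from Lemma 2.2 with $2\Lambda$ in place of $\Lambda$. For $n>2L$, estimate (11) gives
$$\sum_j\int_{|\tau|<L,\ |y|<L}D[v_j]\le CL^2\ell^{-3}n^{-1/2}=CL^2n.$$
Hence $e(v_j)\le\varepsilon$ for all but $CL^3n$ cells. We conclude that $n^{-2}\sum_je(v_j)\le C\varepsilon+CL^3/n$. ∎

*Proof of Proposition 3.1.* Define $q^n(s,\zeta)=\sqrt n\,q(ns,\sqrt n\,\zeta)$ for $s\ge2/n$. Each $q^n(s)$ has mass $M$ and is supported in $[0,\Lambda\sqrt s]$. It satisfies $0\le q^n\le\zeta^+/s$ and $TV(\zeta q^n)\le C$. When $s$ stays in a compact subset of $(0,\infty)$, these functions lie in a compact subset of $L^1(\mathbb R)$.

Integrating (4) in $x$ gives $q^n_s+J^n_\zeta=0$, with $\|J^n(s)\|_1\le\Lambda Ms^{-1/2}$. This provides weak equicontinuity in time. So $(q^n)$ is relatively compact in $C_{\rm loc}((0,\infty);L^1)$.

Let $\eta$ be a smooth convex function with $\eta(0)=0$, and let $\phi(r)=\int_0^r\xi\,\eta'(\xi)\,d\xi$. Integrate (8) in $x$, with $\psi(\sigma)=\eta'(\sqrt n\,\sigma)$:
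$$\partial_\tau\int\psi(\sigma)u\,dx+\partial_y\int\psi(\sigma)(k-1)t\,u^{k+1}dx\le0.$$
If $u$ is replaced by $N_q$, the two integrals become $\int_0^q\psi\,d\sigma$ and $\int_0^q\sigma\psi\,d\sigma$. Moreover,
$$(k-1)t\,|u^{k+1}-N_q^{k+1}|\le C\tau^{-1/2}|u-N_q|.$$
After rescaling, Lemma 3.2 therefore gives
$$\partial_s\big(\eta(q^n)+r_1^n\big)+\partial_\zeta\big(\phi(q^n)+r_2^n\big)\le0,\qquad r^n_1,r_2^n\to0\ \text{ in }L^1_{\rm loc}(\{s>0\}).$$

Every limit point of $(q^n)$ is thus a non-negative entropy solution of $q_s+(q^2/2)_\zeta=0$. It has mass $M$ and support in $[0,\Lambda\sqrt s]$, so its initial trace is $M\delta_0$. By (A3) it equals $m_M$. Taking $s=1$, we obtain $\|q(\tau)-m_M(\tau)\|_1\to0$.

By (10), $u\le W_M$ for $y<\sqrt{2M\tau}$, while $W_M=0$ for larger $y$. Hence $\|u(t)-W_M(t)\|_1=\|q(\tau)-m_M(\tau)\|_1$, which tends to zero. ∎

## 4 Proofs of Theorems 1.1 and 1.2

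The reduction to the model equation needs a rough decay estimate.

**Lemma 4.1.** *Assume* (F)*. If $a\ge0$ is bounded and compactly supported, then $\|S_ta\|_\infty=O(t^{-1/k})$.*

*Proof.* We compare with a solution that depends on $x$ alone. It is then enough to consider a compactly supported solution $v\ge0$ of $v_t+g(v)_x=0$, where $g=f_1$.

Suppose that $H_\infty:=\lim\|v(t)\|_\infty$ is positive. The flux $g$ is not affine on $[0,H_\infty]$. So there are $c_1,c_2\in[0,H_\infty)$ for which the slopes
$$s_i=\frac{g(H_\infty)-g(c_i)}{H_\infty-c_i}$$
satisfy $s_1>s_2$. Take $H'<H_\infty<H$, both close to $H_\infty$. From some time on, $v$ lies below translates of the two Riemann solutions with data $(0,H)$ and $(H,0)$.

Let $\underline g$ and $\overline g$ be the convex and concave envelopes of $g$ on $[0,H]$. The set $\{v>H'\}$ is then contained in
$$\underline g'(H')\,t-C\le x\le\overline g'(H')\,t+C.$$
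The envelopes are uniformly Lipschitz and agree with $g$ at $H$. By convexity, as $H-H'\to0$,
$$\underline g'(H')\ge\frac{\underline g(H')-g(c_1)}{H'-c_1}=s_1+o(1).$$
Likewise $\overline g'(H')\le s_2+o(1)$. So $\{v>H'\}$ is empty at large times, a contradiction.

Hence $v$ eventually takes its values in an interval $[0,s_0]$ on which $g$ is strictly convex. The conclusion follows from (A3). ∎

*Proof of Theorem 1.1.* Say that $w$ *has a profile* if $\|w(t)-W_{M(z)}(t)\|_1\to0$ for some integrable $M\ge0$. This property is invariant under time shifts, by dominated convergence. It is also stable under approximation:

> If for each $\delta>0$ there is a $w_\delta$ which has a profile and satisfies $\limsup_{t\to\infty}\|w(t)-w_\delta(t)\|_1\le\delta$, then $w$ has a profile.

Indeed, by (9), the corresponding functions $M_\delta$ form a Cauchy family in $L^1$.

Suppose first that $0\le a\in C_c^1$. Let $g(s)=(s^k,s^{k+1},0)$ in the resonant case, and $g=(f_1,0)$ otherwise. Then $f'-g'=O(s^{k+1})$. Denote by $S^g$ the semigroup for the flux $g$. We apply (A4) on successive unit time intervals, and use the contraction property of $S^g$ and Lemma 4.1. For large integers $T$ and all $t\ge T$,
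$$\|u(t)-S^g_{t-T}u(T)\|_1\le C\,TV(a)\sum_{n\ge T}n^{-(k+1)/k}\le CT^{-1/k}.$$

The semigroup $S^g$ acts separately on each slice $z={\rm const}$. On each slice we use Proposition 3.1 in the resonant case, and (A3) in the other. By dominated convergence in $z$, the function $S^g_{t-T}u(T)$ has a profile. Hence so does $u$. By density and contraction, the same holds for every non-negative $a\in L^1$.

Now let $a$ have any sign. By comparison, $u^+(t)\le S_{t-T}u^+(T)$. Conservation of mass then gives
$$\|S_{t-T}u^+(T)-u^+(t)\|_1=\|u^+(T)\|_1-\|u^+(t)\|_1.$$
The function $\|u^+(t)\|_1$ is non-increasing, so the right-hand side tends to zero as $T\to\infty$, uniformly in $t\ge T$. Thus $u^+$ has a profile.

Finally, $-u$ solves (1) with the flux $-f(-s)$. This flux has our normal form in the coordinates $(-1)^{k+1}x$, $(-1)^ky$, $z$. This gives the assertion about $u^-$. ∎

*Proof of Theorem 1.2.* Choose $b\in C^1_c(\mathbb R^2)$ such that $|a|\le b(x,y)$. Solutions independent of $z$ solve (4) with $k=2$, and that equation is invariant under $(u,x)\mapsto(-u,-x)$. The upper bound therefore follows from comparison and Lemma 3.1.

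Suppose that $M_+\neq0$, and choose $c>0$ with $c^4<2\|M_+\|_\infty$. By (3), the quantity
$$\big\|\big(W_{M_+}(t)-c\,t^{-1/2}(\log t)^{-1/4}\big)^+\big\|_1$$
is positive and independent of $t$. Theorem 1.1 then forces $\|u(t)\|_\infty>c\,t^{-1/2}(\log t)^{-1/4}$ for large $t$. The case $M_-\ne0$ is the same. ∎

## 5 Source solutions: proof of Theorem 1.3

From now on the equation is (4) with $k=2$, and $M$ is the total mass. We denote by $\pi$ the projection on the $x$-axis. The logarithmic energy of a compactly supported measure $\rho\ge0$ on $\mathbb R$ is
$$\Sigma(\rho)=\iint\log\frac1{|x-x'|}\,d\rho(x)\,d\rho(x').$$
A Borel set has zero capacity, or is *polar*, if it is null for every such measure of finite energy.

### 5.1 The condition is necessary

Let $u$ be a source solution. Testing the equation with $y$ truncated at $\pm L$ gives
$$\int_0^1\!\!\iint_{|y|<L}u^3\,dx\,dy\,dt\le2LM.\tag{12}$$

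Represent $u$ on $[\varepsilon,1]$ by trajectories, as in (A5). Keep only those whose two endpoints lie in $[-L,L]^2$. Both coordinates are monotone along trajectories, so these stay in the square. The family $(u(t))_{0<t\le1}$ is tight. Hence the discarded mass is at most some $\beta(L)$, which does not depend on $\varepsilon$ and tends to zero as $L\to\infty$.

Let $\tilde u\le u$ be the density of the remaining trajectories. Set $\rho=\int\tilde u\,dy$ and $j=\int\tilde u\,u\,dy$, so that $\rho_t+j_x=0$. By (12) and Hölder's inequality, $\rho$ is bounded in $L^3_{t,x}$ and $j$ in $L^{3/2}_{t,x}$, uniformly in $\varepsilon$.

We now use a computation familiar from random matrix theory [5]. The derivative of the logarithmic potential of $\rho$ is a multiple of its Hilbert transform $\mathcal H\rho$, and $\mathcal H$ is bounded on $L^3$. After a mollification in $x$, this gives
$$|\Sigma(\rho(\varepsilon))-\Sigma(\rho(1))|\le C\int_\varepsilon^1\!\!\int|j\,\mathcal H\rho|\,dx\,dt\le C_L.$$
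Since $\rho(1)\le2L\|u(1)\|_\infty$, the energies $\Sigma(\rho(\varepsilon))$ are bounded.

Let $\varepsilon\to0$. By lower semicontinuity, a weak limit point of $\rho(\varepsilon)$ has finite energy. It is at most $\pi_\#\mu$, and its mass is at least $M-\beta(L)$. So $\pi_\#\mu(E)\le\beta(L)$ for every polar set $E$. It remains to let $L\to\infty$.

### 5.2 An a priori estimate

Sufficiency rests on a bound for the total transport in the $y$-direction.

**Proposition 5.1.** *There is an absolute constant $C$ such that, for $0\le a\in C^1_c(\mathbb R^2)$ with marginal $\rho=\int a\,dy$, and for all $T>0$,*
$$\mathcal A:=\int_0^T\!\!\iint u^3\le C\sqrt{M\mathcal E},\qquad \mathcal E:=\iint\log^+\frac{CM^{1/4}\sqrt T}{|x-x'|}\,\rho(x)\rho(x')\,dx\,dx'.$$

*Proof.* Let $\Omega=(0,T)\times\mathbb R^2$ and fix $\delta\in(0,1)$. The symbol $\omega(\delta)$ stands for universal quantities that tend to zero with $\delta$. We note that $\mathcal A$ is finite and that $\|u(t)\|_3$ is non-increasing.

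**Step 1: regularity in $t$ and $x$.** For $h>0$, $\lambda\in[1,1+\delta]$ and $|\alpha|\le\delta$, let
$$\Phi(t,x,y)=(\lambda t,\,x+\alpha ht,\,y).$$
Given $\eta\in(0,1)$, let $E_h$ be the set of $p\in\Omega$ such that one of $u(p),u(\Phi p)$ is $\le h$ and the other is $\ge(1+\eta)h$. We claim that
$$\int_0^\infty h^2\sup_{\lambda,\alpha}|E_h|\,dh\le C_\eta\,\delta^{1/16}\mathcal A.\tag{13}$$
This is velocity averaging, by the resolvent decomposition of [11]. We give the argument because the homogeneity matters. In this step, constants may depend on $\eta$.

First take $h=1$ and $2<t<4$, and put $B=\|(u(1)-\frac12)^+\|_1$. Let $\vartheta$ increase smoothly from $0$ to $1$ on $[1,1+\eta]$. Let $\varphi\in C_c^\infty(1,9)$ equal $1$ on $[2,8]$. Set
$$g=\varphi(t)\,\vartheta'(\xi)\,\mathbf 1_{\{u>\xi\}},\qquad \mathcal T=\partial_t+2\xi\partial_x+3\xi^2\partial_y.$$
By (A1), we have $\mathcal Tg=\partial_\xi m_1+m_0$. The masses of the measures $m_0,m_1$ are at most $CB$, and so is $\|g\|_{L^2}^2$.

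For frequencies of size $2^i$ in $(t,x,y)$, write
$$g=\kappa(\kappa+\mathcal T)^{-1}g+(\kappa+\mathcal T)^{-1}(\partial_\xi m_1+m_0),\qquad\kappa=2^{3i/4},$$
and integrate in $\xi$. The symbol of $\mathcal T$ is quadratic in $\xi$, so its modulus is below $2^is$ on a set of $\xi\in[1,2]$ of measure $O(\sqrt s)$. By Cauchy–Schwarz, the first term has $L^2$-norm at most $C(\kappa2^{-i})^{1/4}\sqrt B$.

For the second term, use $(\kappa+\mathcal T)^{-1}=\int_0^\infty e^{-\kappa s}e^{-s\mathcal T}ds$ and integrate by parts in $\xi$. Its $L^1$-norm is at most $C(2^i\kappa^{-2}+\kappa^{-1})B$.

Summing over $i>I$, and calling $g_0$ the low-frequency part, we find $\varphi\,\vartheta(u)=g_0+g_1+g_2$ with
$$\|\nabla g_0\|^2_{L^2}\le C4^IB,\qquad\|g_1\|_{L^1}\le C2^{-I/2}B,\qquad\|g_2\|^2_{L^2}\le C2^{-I/8}B.$$
On $E_1\cap\{2<t<4\}$, the values of $\varphi\,\vartheta(u)$ at $p$ and $\Phi p$ differ by $1$, while $|\Phi p-p|\le C\delta$. Chebyshev's inequality, with $2^I\approx\delta^{-1/2}$, bounds the measure of this set by $C\delta^{1/16}B$.

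By the scaling (5), it follows that
$$|E_h\cap\{2s<t<4s\}|\le C\delta^{1/16}\,\frac sh\,\|(u(s)-h/2)^+\|_1.$$
Multiply by $h^2$, integrate in $h$, and sum over $s=2^{-i}T$ with $i\ge2$. Since $\sum s\|u(s)\|_3^3\le2\mathcal A$, we obtain (13).

**Step 2: regularity in $y$.** Take $\lambda=1+\delta$ and $\alpha=0$. We have the pointwise bound
$$|u^3\circ\Phi-u^3|\le3\eta\max(u,u\circ\Phi)^3+3\int_0^\infty h^2\mathbf 1_{E_h}\,dh.$$
Since $\eta$ is arbitrary, (13) shows that $V(t,x,y):=\lambda^3u^3(\lambda t,x,y)$ satisfies $\|V-u^3\|_{L^1(\Omega)}\le\omega(\delta)\mathcal A$.

For each $y_0$, the function $w=\lambda u(\lambda t,x,y_0+(y-y_0)/\lambda)$ is a solution. Integrate Kružkov's inequality for $|w-u|$ over $0<t<T$ and $y_0<y<y_0+\lambda b$, where $b>0$. The flux in $y$ is $|w^3-u^3|$. With norms taken in $L^1((0,T)\times\mathbb R)$, we get for almost every $y_0$
$$\|V(y_0+b)-u^3(y_0+\lambda b)\|\le\|V(y_0)-u^3(y_0)\|+\int_{y_0}^{y_0+\lambda b}\!\!\int(w(0)+a)\,dx\,dy.$$
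Integrate in $y_0$. The last term contributes $(\lambda^2+\lambda)bM\le6bM$. By the triangle inequality,
$$\|u^3(\cdot,\cdot,\cdot+l)-u^3\|_{L^1(\Omega)}\le\omega(\delta)\mathcal A+6bM\qquad\text{for }|l|\le\ell:=\delta b.\tag{14}$$

Define $F_h=\{2h\le u\le3h\}$ and $G_h=\{h<u<4h\}$, as subsets of $\Omega$. For $|\alpha|\le\delta$ and $|l|\le\ell$, we claim that
$$\int_0^\infty h^2\,\big|\{p\in F_h:\ p+(0,\alpha ht,l)\notin G_h\}\big|\,dh\le\omega(\delta)\mathcal A+CbM.\tag{15}$$
To see this, consider the intermediate point $p'=p+(0,\alpha ht,0)$. If $u(p')\notin(\frac32h,\frac72h)$, then $p$ belongs to a set $E_{3h/2}$ or $E_{3h}$ with $\eta=\frac16$, and (13) applies. Otherwise $u^3$ changes by at least $h^3$ between $p'$ and $p'+(0,0,l)$. Then (14) applies, because the integral of $dh/h$ over $\{\frac32h<u(p')<\frac72h\}$ is a constant.

**Step 3: the origin of the mass.** Let $\Pi$ be the measure on trajectories $(X,Y)$ given by (A5). Then $\mathcal A=\iint\dot X^2\,dt\,d\Pi$. For $K\ge1$, let $u^\sharp(t)\le u(t)$ be the density of those trajectories for which
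$$X(t)-X(0)>Kt\dot X(t).$$
Hardy's inequality, $\int_0^Tt^{-2}(X(t)-X(0))^2dt\le4\int_0^T\dot X^2dt$, gives
$$\int_\Omega u^\sharp u^2\le4K^{-2}\mathcal A.\tag{16}$$

**Step 4: a covering.** We have $\int_0^\infty h^2|F_h|\,dh=c_0\mathcal A$ for an absolute constant $c_0>0$. For each $(t,h)$, put $r=ht$ and tile the plane by a grid of rectangles $Q$ of size $\delta r\times\ell$. We split this integral according to three types of rectangles. Sections at time $t$ are understood.

*Type 1: $|Q\cap G_h|\le|Q|/2$.* Then
$$|Q\cap F_h|\le2|Q|^{-1}\,|Q\cap F_h|\,|Q\setminus G_h|.$$
Averaging (15) over $\alpha$ and $l$, we see that these rectangles contribute at most $\omega(\delta)\mathcal A+CbM$.

*Type 2: $\int_{Q\cap G_h}u^\sharp\ge h|Q|/4$.* These contribute at most
$$4\int_0^\infty h\int_{G_h}u^\sharp\,dh\le2\int_\Omega u^\sharp u^2\le8K^{-2}\mathcal A.$$

*Type 3: the others.* They satisfy $\int_{Q\cap G_h}(u-u^\sharp)\ge h|Q|/4$. The trajectories counted in this integral have moved by at most $4Kr$ in the $x$-direction. Let
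$$\mathfrak m(x,r)=\int_{|x'-x|\le5Kr}\rho(x')\,dx'.$$
If $\nu$ rectangles of type 3 meet the vertical line of abscissa $x$, then $\nu\,h\,\delta r\ell/4\le\mathfrak m(x,r)$. Their total height $\nu\ell$ is thus at most $4\mathfrak m/(\delta hr)$, and it vanishes unless $h\le4\mathfrak m/(\delta r\ell)$. By (A2), it also vanishes unless $r\le r_0:=CM^{1/4}\sqrt T$.

Since $dt=dr/h$, the contribution of type 3 is at most
$$\frac{16}{\delta^2\ell}\int_0^{r_0}\!\!\int\frac{\mathfrak m(x,r)^2}{r^2}\,dx\,dr\le\frac{160K}{\delta^3b}\iint\log^+\frac{10Kr_0}{|x-x'|}\,\rho(x)\rho(x')\,dx\,dx'.$$

Now fix $\delta$ small and $K$ large, so that the terms in $\mathcal A$ from types 1 and 2 are absorbed by $c_0\mathcal A$. We obtain $\mathcal A\le C(bM+\mathcal E/b)$ for every $b>0$. Optimizing in $b$ ends the proof. ∎

### 5.3 The condition is sufficient

Suppose first that $\mu$ is compactly supported and that $\Sigma(\pi_\#\mu)<\infty$. Let $a_n$ be mollifications of $\mu$, and let $u_n(t)=S_ta_n$.

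The kernel $\log^+(r/|x|)$ is a superposition of tent functions, hence positive definite. Therefore mollification does not increase $\mathcal E$. Moreover, the value $\mathcal E_T$ of $\mathcal E$ for $\pi_\#\mu$ tends to zero with $T$. By Proposition 5.1 and (A2), every bounded $1$-Lipschitz function $\varphi$ satisfies
$$\Big|\int\varphi\,(u_n(T)-a_n)\Big|\le\int_0^T\!\!\iint(u_n^2+u_n^3)\le CM^{5/4}\sqrt T+C\sqrt{M\mathcal E_T}.\tag{17}$$

In particular, the sequence $u_n(t)$ is tight. By (A1) and (A2), a subsequence converges in $L^1(\mathbb R^2)$ for almost every $t>0$. By contraction, it converges for every $t>0$. By (17), the limit is a source solution with datum $\mu$.

In the general case, the potential
$$U(x)=\int\log^+\frac1{|x-x'|}\,d\pi_\#\mu(x')$$
is finite outside a polar set, by (A6). It is thus finite $\pi_\#\mu$-almost everywhere. Let $\mu_i$ be the restriction of $\mu$ to $\{U(x)\le i,\ |x|+|y|\le i\}$. These measures increase to $\mu$, and their marginals have finite energy.

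Using the same mollifiers and a diagonal subsequence, we obtain source solutions $u_i$ with data $\mu_i$, which increase with $i$. The distance $\|u_i(t)-u_j(t)\|_1$ equals the difference of the masses. So $u_i(t)$ converges in $L^1$, uniformly in $t>0$. The limit is bounded at positive times by (A2), and it is a source solution with datum $\mu$. This proves Theorem 1.3. ∎

## A Auxiliary statements

**(A1) Kinetic formulation and compactness** [8]. Let $u\ge0$ be a bounded, integrable entropy solution of (1). For $\xi>0$ one has $(\partial_t+f'(\xi)\cdot\nabla)\mathbf 1_{\{u>\xi\}}=\partial_\xi m$. Here $m\ge0$, and the mass of $m(\cdot,\xi)$ in $\{t>s\}$ is at most $\|(u(s)-\xi)^+\|_1$. Moreover, every locally bounded sequence of entropy solutions of (4) is relatively compact in $L^1_{\rm loc}$.

**(A2) Dispersion.** For equation (4), there are $C,\gamma_0>0$ such that $0\le a\le1$ implies $\|S_1a\|_\infty\le C\|a\|_1^{\gamma_0}$ [16]. When $k=2$, one has $\|S_ta\|_\infty\le C\|a\|_1^{1/4}t^{-1/2}$ for every $a\in L^1(\mathbb R^2)$ [15].

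**(A3) One space dimension** [7, 9, 4]. Let $g(s)=s^k+O(s^{k+1})$ be smooth, and strictly convex on $[0,s_0]$. A solution of $v_t+g(v)_x=0$ whose datum is compactly supported, has values in $[0,s_0]$ and has mass $m$ satisfies $\|v(t)\|_\infty=O(t^{-1/k})$ and $\|v(t)-N_m(t)\|_1\to0$. The function $m_M$ is the only non-negative entropy solution of $q_\tau+(q^2/2)_y=0$ which tends narrowly to $M\delta_0$ as $\tau\to0$.

**(A4) Dependence on the flux** [10, 3]. If $a\in L^1\cap BV$ takes values in $[0,H]$, then $TV(S^f_ta)\le TV(a)$ and
$$\|S^f_ta-S^g_ta\|_1\le C\,t\,TV(a)\max_{[0,H]}|f'-g'|.$$

**(A5) Superposition** [1, Theorem 8.2.1]. Let $u\ge0$ be a bounded, integrable solution of the planar Burgers equation on a compact time interval. There is a positive measure $\Pi$ on Lipschitz curves $(X,Y)$ whose marginal at time $t$ is $u(t)\,dx\,dy$. Along $\Pi$-almost every curve, $(\dot X,\dot Y)=(u,u^2)$ at almost every time.

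**(A6) Potentials** [12]. The set where the logarithmic potential of a compactly supported finite measure is infinite is polar.
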